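\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\be}{\beta}
\newcommand{\ep}{\epsilon}
\newcommand{\hT}{\widehat T}
\newcommand{\tS}{\widetilde S}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Unitary representations of toroidal 3-manifolds]{Unitary Representations of Bounded Dimension for Toroidal 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a closed, orientable, irreducible, toroidal 3-manifold is either $\ZZ^3$ or has an irreducible unitary representation of dimension between 2 and 6. No assumption is made on the homology. The representation is assembled from a chain of $U(2)$ representations of the two sides of the torus, which are supplied by holonomy perturbations and a global bifurcation argument. The same bound follows for every closed orientable 3-manifold with nonabelian fundamental group which has no hyperbolic rational homology sphere as a summand.
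\end{abstract}
\maketitle

\section{Introduction}

This paper shows that an incompressible torus in a closed irreducible 3-manifold other than $T^3$ forces the fundamental group to have a nonabelian representation in $U(6)$. For integer homology spheres, $SU(2)$ representations were found in \cite{LPZ}. We remove the hypothesis on the homology.

Whether every homology sphere other than $S^3$ has a nonabelian $SU(2)$ representation is an old question \cite[Problem 3.105(A)]{Ki}. Building on work of Kronheimer and Mrowka \cite{KM1}, Zentner \cite{Z} answered it for splices of knots in $S^3$. Lidman, Pinz\'on-Caicedo and Zentner \cite{LPZ} then treated all toroidal homology spheres, and Baldwin and Sivek \cite{BS} gave another proof. Ghosh, Sivek and Zentner \cite{GSZ} used related methods to find $SL(2,\CC)$ representations when the first homology is 2-torsion.

Some restriction on the homology is unavoidable in these results. Motegi \cite{M} glued torus knot exteriors to obtain toroidal manifolds all of whose $SU(2)$ representations are abelian; see \cite{SZ} for more examples. Residual finiteness \cite{Hem} provides nonabelian unitary representations, but it gives no control of their dimension. The problem which remains is whether one group $U(n)$ serves for all manifolds. We settle it for toroidal manifolds, and consequently for all prime manifolds except hyperbolic rational homology spheres.

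The argument occupies five sections. Section \ref{s2} attaches a subset of a 2-torus to the $U(2)$ representations of a manifold with torus boundary. Section \ref{s3} studies this set using holonomy perturbations, and Section \ref{s4} studies it using bifurcation from the abelian representations. Section \ref{s5} contains the gluing construction, and Section \ref{s6} applies it to closed manifolds.

Call a representation \emph{abelian} if its image is abelian. A unitary representation is nonabelian exactly when it has an irreducible summand of dimension at least two. Our main result is the following (Theorem \ref{main}).

\medskip\noindent
{\bf Theorem.} {\it Let $Y$ be a closed, connected, orientable 3-manifold with nonabelian fundamental group, no prime summand of which is a hyperbolic rational homology sphere. Then $\pi_1Y$ has an irreducible unitary representation of dimension $n$ for some $2\le n\le 6$. In particular, this holds if $Y$ is irreducible and toroidal and $Y\ne T^3$.}
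\medskip

Here is a sketch of the main case, in which $Y=M_1\cup_TM_2$ is a rational homology sphere. A $U(2)$ representation of $M_i$ restricts to a sum of two characters of $T$. From these we extract two angles $(z,f)$ which are unchanged when the representation is twisted by a character of $M_i$. Let $S_i$ be the set of pairs which occur. Given $n$ points lying alternately in $S_1$ and $S_2$, and satisfying
$$z_{j-1}+f_j+z_{j+1}=0,\qquad z_0=z_{n+1}=0,$$
one can twist the corresponding representations so that consecutive ones share a character of $T$. They then form overlapping blocks of a $U(n+1)$ representation of $\pi_1Y$. Twisted $SU(2)$ representations of knot complements appear in the work of Boden, Herald and Kirk \cite{BHK}, and Boden and Himpel \cite{BH} glue reducible $SU(3)$ representations across a splicing torus.

Suppose that $Y$ has no nonabelian $U(2)$ representation. Outside one exceptional case, we show that each $S_i$ contains a loop on which $z$ has degree one. When the longitudinal filling of $M_i$ has no nonseparating sphere, this follows by Zentner's method. Otherwise its instanton homology vanishes. In that situation we use dihedral representations, or a signed count of the branches leaving a circle of abelian representations. The exceptional case is handled by an area argument.

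Restricted to the two loops, the equations above define self-maps of tori. One zero of such a map may be abelian, and we have no control of its multiplicity. However, for one of $n=2,3,5$ there is a map of degree $\pm2$. It has two distinct zeros, and one of them gives the desired representation.

\bigskip
\noindent{\bf Notation.} Manifolds are connected and oriented. We write $\TT=\RR/\ZZ$ and $e(x)=e^{2\pi ix}$. Characters are homomorphisms to $\TT$, regarded as $U(1)$ representations by means of $e$. A representation of a manifold means one of its fundamental group. For a torus $T$ we set $\hT=\Hom(H_1(T),\TT)$. An $SU(2)$ representation of $T$ has the form $e(\xi)\oplus e(-\xi)$, and we call $\pm\xi\in\hT$ its characters.

\section{U(2) representations of knot manifolds}\label{s2}

In this section we define the set $S(M,\ga)$ and establish those of its properties which need no gauge theory.

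\subsection{Knot manifolds}

A \emph{knot manifold} is a compact irreducible 3-manifold $M$ with $b_1(M)=1$ whose boundary is an incompressible torus $T$. The kernel of $H_1(T)\to H_1(M)$ is generated by $o\la$, where $\la$ is primitive and $o\ge1$. Define
$$\ell\colon\hT\to\TT,\qquad \ell(a)=a(o\la).$$
Since $\TT$ is divisible, $a$ extends to a character of $M$ if and only if $\ell(a)=0$. The group $H_1(M,T)\cong H^2(M)$ is isomorphic to the torsion subgroup of $H_1(M)$. Hence $M$ has a nontrivial character vanishing on $T$ if and only if $H_1(M)\not\cong\ZZ$.

A generator of $H_2(M,T)$ is represented by a connected surface $F$ whose boundary consists of $o$ coherently oriented copies of $\la$. In the Dehn filling $M(\la)$ it caps off to a surface $\widehat F$ generating $H_2(M(\la))$. If $M(\la)$ contains a nonseparating sphere, then
\begin{equation}\label{sum}
M(\la)=(S^1\times S^2)\,\#\,Y',\qquad b_1(Y')=0,
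\end{equation}
and the sphere has intersection number $\pm o$ with the core of the filling. We divide knot manifolds into four types.
\begin{description}
\item[Type I] $M(\la)$ contains no nonseparating sphere.
\item[Type IIa] Equation (\ref{sum}) holds and $o$ is even.
\item[Type IIb] Equation (\ref{sum}) holds, $o$ is odd, and $o\ge3$.
\item[Type IIc] Equation (\ref{sum}) holds and $o=1$.
\end{description}

\begin{lem}\label{minus}
If $M$ has Type IIb or IIc, then no $SU(2)$ representation of $M$ sends $\la$ to $-I$.
\end{lem}
\begin{proof}
The sphere meets $M$ in a planar surface with an odd number of boundary components. Thus a product of an odd number of conjugates of $\la^{\pm1}$ is trivial.
\end{proof}

\subsection{The boundary image}

Fix a class $\ga\in H_1(T)$, not necessarily primitive, with $\ga\cdot\la\ne0$.

\begin{defn}
Let $S=S(M,\ga)\subset\TT^2$ be the set of points
$$(z,f)=\big(\ell(a),\,(a-b)(\ga)\big),$$
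where $(a,b)\in\hT\times\hT$ runs over the pairs for which $e(a)\oplus e(b)$ extends to a $U(2)$ representation $\si$ of $M$. We call $\ga$ an \emph{abelian class} if no irreducible $U(2)$ representation of $M$ sends it to a scalar.
\end{defn}

Twisting $\si$ by a character of $M$ does not change $(z,f)$. Taking determinants gives $\ell(b)=-\ell(a)$, so interchanging $a$ and $b$ shows that $S=-S$. The reducible representations give exactly the circle $\{z=0\}$. In particular, $\si$ is irreducible whenever $z\ne0$. If $\ga$ is abelian, it follows that
\begin{equation}\label{gap}
S\cap\{f=0\}=\{(0,0)\}.
\end{equation}

Assume from now on that $\ga$ is abelian. Let $\tS$ be the preimage of $S$ in the square $Q=[0,1]^2$, with $z$ horizontal. It is compact and subanalytic, so it has finitely many components and they are path connected. It contains the vertical sides of $Q$ and meets the horizontal sides only at the corners. We say that $S$ \emph{crosses} if the two vertical sides lie in the same component of $\tS$.

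\begin{lem}\label{loop}
\begin{enumerate}
\item[(i)] If $S$ crosses, there is a loop $\Gamma=(z,f)\colon\TT\to S$ with $\deg z=1$ and $|\deg f|\le1$ such that $\Gamma^{-1}(0,0)$ has at most one point.
\item[(ii)] If $S$ does not cross, there is a smooth, properly embedded arc in $Q-\tS$ from $(\frac12,0)$ to $(\frac12,1)$ which is vertical near its ends.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), take a path in $\tS$ from $(0,f_0)$ to $(1,f_1)$ whose interior has $0<z<1$. Its interior lies in the open square by (\ref{gap}). If both ends are corners, the path projects to a loop in $\TT^2$. Otherwise close it up along $z=0$, using the segment of $[0,1]$ from $f_1$ to $f_0$. In either case $f$ takes the value $0\in\TT$ at most once, which also gives $|\deg f|\le1$.

For (ii), choose a smooth function on $Q$ equal to $0$ on the component of $\tS$ containing the left side and to $1$ on the rest of $\tS$. A generic intermediate level set has an odd number of ends on the bottom side, so it contains an arc from bottom to top. Slide its ends along the open horizontal sides, which miss $\tS$.
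\end{proof}

The next lemma is a form of Klassen's criterion \cite{Kl}.

\begin{lem}\label{corner}
Suppose $H_1(M)\cong\ZZ$, and let $p=|\ga\cdot\la|$. If $(0,0)$ lies in the closure of $S-\{z=0\}$, then the Alexander polynomial of $M$ vanishes at a $p$-th root of unity different from $1$. In particular $p>1$.
\end{lem}
\begin{proof}
Let $\mu\in\pi_1T$ generate $H_1(M)$. Take irreducible representations $\si_n$ whose coordinates tend to $(0,0)$. After twisting and conjugating, they take values in $SU(2)$, the matrices $\si_n(\mu)$ are diagonal, and a subsequence converges. The limit sends $\ga$ to a scalar, so it is abelian, and hence diagonal.

Let $(\alpha_n,\be_n)$ be the first row of $\si_n$, and put $\chi=\lim\alpha_n^2$. Then $\chi(\ga)=1$. Divide $\alpha_n\be_n$ by the maximum of $|\be_n|$ on a finite generating set. A subsequence converges to a nonzero cocycle $c$, with $c(gh)=c(g)+\chi(g)c(h)$ and $c(\mu)=0$. Since $\mu$ generates $H_1(M)$, the cocycle $c$ is neither a homomorphism nor a coboundary. Thus $\chi\neq1$ and $H^1(M;\CC_\chi)\ne0$, so $\chi(\mu)$ is a root of the Alexander polynomial.
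\end{proof}

\subsection{Dihedral representations}

\begin{prop}\label{IIa}
If $M$ has Type IIa and $\ga$ is abelian, then $S$ crosses.
\end{prop}
\begin{proof}
Let $\chi\colon\pi_1M\to\{\pm1\}$ be mod 2 intersection with the sphere in (\ref{sum}). It is trivial on $T$ because $o$ is even. By duality, the image of $H^1(M;\RR_\chi)\to H^1(T;\RR)$ is a line. Choose a cocycle $\varphi$ with $\varphi|_T\ne0$.

We claim $\varphi(\la)\ne0$. Otherwise $\varphi$ descends to $\pi_1M(\la)=\ZZ*\pi_1Y'$. It vanishes on $\pi_1Y'$, since $\chi$ is trivial there and $b_1(Y')=0$. As $\chi$ is $-1$ on the generator of $\ZZ$, the cocycle $\varphi$ is then a coboundary. But coboundaries vanish on $T$.

For $s\in\RR$, the pair $(s\varphi,\chi)$ defines a representation in $\TT\rtimes\{\pm1\}=O(2)\subset U(2)$ with boundary characters $\pm s\varphi|_T$. Along this path $z=so\varphi(\la)$ goes around the circle. By (\ref{gap}), the part with $0\le z\le 1$ lifts to $\tS$.
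\end{proof}

\section{Perturbations}\label{s3}

In this section we treat Types I and IIc.

\subsection{Results from gauge theory}

Let $N$ be a closed 3-manifold. A class $w\in H^2(N;\ZZ)$ is \emph{admissible} if it is odd on some closed oriented surface. The instanton homology $I^w(N)$, taken with complex coefficients, is relatively $\ZZ/8$-graded. It is built from the projectively flat connections with fixed determinant on a $U(2)$ bundle with $c_1=w$, modulo gauge transformations of determinant one. It vanishes if some holonomy perturbation of the flatness equation has no solutions.

\begin{thm}[\cite{KM2,Sc}]\label{nonzero}
Let $w$ be admissible.
\begin{enumerate}
\item[(i)] If $N$ is irreducible, then $I^w(N)\ne0$. If moreover $w$ is odd on a connected surface $R$ of genus $g\ge2$ which minimizes genus in its homology class, then $\dim I^w(N)\ge4$.
\item[(ii)] If $b_1(N)=1$ and $N$ contains no nonseparating sphere, then $I^w(N)\ne0$.
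\end{enumerate}
\end{thm}

Part (i) follows from \cite[Theorem 7.21]{KM2}, which shows that $2g-2$ is an eigenvalue of the operator $\mu(R)$. This operator has degree $-2$, so its spectrum is invariant under multiplication by $i$. For (ii), write $N=N_1\#N_2$ with $N_1$ irreducible and $b_1(N_2)=0$. For admissible classes, $I^w$ is nonzero exactly when the framed group $I^\#$ is \cite[Theorem 1.3]{Sc}. The framed group satisfies a K\"unneth formula, and for any bundle on $N_2$ it has Euler characteristic $|H_1(N_2)|$ \cite[Corollary 1.4]{Sc}. So (ii) follows from (i).

Give $\hT$ a translation invariant area form, and call a function on it \emph{even} if it is invariant under $\xi\mapsto-\xi$.

\begin{thm}[{\cite[Sections 2--4]{Z}}]\label{shear}
Let $T\times[0,1]\subset N$ be a thickened torus over which the adjoint bundle is lifted to an $SU(2)$ bundle. Let $\psi$ be the time one map of a time dependent even Hamiltonian on $\hT$, and let $\ep>0$. There is a holonomy perturbation supported in $T\times(0,1)$ such that the characters $\pm\xi_0,\pm\xi_1$ of any perturbed flat connection on the two boundary tori satisfy $d(\psi(\xi_0),\pm\xi_1)<\ep$.
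\end{thm}

Zentner approximates $\psi$ by a composite of shears, and realizes each shear by a perturbation in one layer of $T\times[0,1]$. The construction does not involve the rest of $N$. We will produce $\psi$ with the following lemma.

\begin{lem}\label{flux}
Let $\iota$ be an involution of a surface preserving an area form. Let $c_t$ be a smooth isotopy of $\iota$-invariant simple closed curves, on each of which $\iota$ is a reflection. Then $c_0$ is carried to $c_1$ by the flow of a time dependent, compactly supported, $\iota$-invariant Hamiltonian.
\end{lem}
\begin{proof}
Contracting the normal velocity with the area form gives an $\iota$-invariant 1-form on $c_t$. Its integral is zero, since $\iota$ reverses the orientation of $c_t$. Extend a primitive to the surface and average over $\iota$.
\end{proof}

\subsection{Knot manifolds of Type I}

\begin{prop}\label{I}
If $M$ has Type I and $\ga$ is abelian, then $S$ crosses.
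\end{prop}
\begin{proof}
Choose a character $\delta$ of $M$ with $\delta(\la)=1/o$. Choose $\eta\in\hT$ with $2\eta=\delta|_T$ and $\eta(\la)=1/(2o)$. A representation with determinant $e(\delta)$ has boundary characters $\eta\pm\xi$. Let $X\subset\hT$ be the compact symmetric set of all $\xi$ which arise. The covering map
$$p\colon\hT\to\TT^2,\qquad p(\xi)=\big(\tfrac12+\ell(\xi),\,2\xi(\ga)\big)$$
commutes with negation and sends $X$ into $S$.

Write $M(\la)=M\cup V$. Let $K$ be a line bundle on the solid torus $V$, with a connection which is flat on a collar of $T$ and has holonomy $\eta$ there. Glue $K^2$ to the flat line bundle on $M$ with holonomy $\delta$, and call the result $L$. Integrating the curvature over $o$ meridian disks gives
$$c_1(L)[\widehat F]\in 2o\big(\pm\tfrac1{2o}+\ZZ\big),$$
so $w=c_1(L)$ is admissible. Consider connections on $L\oplus\CC$ with this determinant. One which is projectively flat over $M$ gives a point $\xi\in X$. One which is projectively flat over $V$ becomes a flat $SU(2)$ connection after tensoring with $K^{-1}$, so its characters lie on the circle $c_0=\{\xi(\la)=0\}$.

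Suppose $S$ does not cross, and let $J$ be the arc of Lemma \ref{loop}(ii). The circle $c_0$ covers $\{z=\frac12\}$. The set $p^{-1}\{f=0\}$ divides it into segments, each of which is the vertical midline of its own lift of $Q$. Negation reflects $c_0$, and its fixed points lie in $p^{-1}\{f=0\}$. It therefore permutes the segments freely. In each pair, replace one segment by the lift of $J$ and the other by the negative of that lift. Since $S=-S$, the resulting simple closed curve $c_1$ misses $X$. It is isotopic to $c_0$ through symmetric curves.

By Lemma \ref{flux}, an even Hamiltonian carries $c_0$ to $c_1$. Apply Theorem \ref{shear} in the collar, with $\ep<d(c_1,X)$. The perturbed equation on $M(\la)$ has no solutions, contradicting Theorem \ref{nonzero}(ii).
\end{proof}

\subsection{Knot manifolds of Type IIc}

Here Lemma \ref{minus} prevents the $SU(2)$ representations from reaching $z=\frac12$, and we prove a substitute for crossing. We need one more known result.

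\begin{thm}[{\cite[Theorem 1.3]{LPZ}}]\label{lpz}
If the knot manifold $M$ is the exterior of a knot in an integer homology sphere whose instanton Floer homology vanishes, then $I^w(M(\la))\neq0$, where $w$ is dual to the core of the filling. In particular, some $SU(2)$ representation of $M$ sends $\la$ to $-I$.
\end{thm}

\begin{prop}\label{IIc}
Suppose $M$ has Type IIc and $\ga$ is abelian. Then:
\begin{enumerate}
\item[(i)] $H_1(M)\not\cong\ZZ$.
\item[(ii)] $\ga\cdot\la=\pm1$.
\item[(iii)] Let $J$ be a path from bottom to top in $(0,\frac12)\times[0,1]$, and let $J'$ be its image under $(z,f)\mapsto(\frac12-z,1-f)$. Then $\tS$ meets $J\cup J'$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a basis $\mu,\la$ of $H_1(T)$ and write $\ga=p\mu+q\la$, with $p\ne0$.

\medskip
For (i), suppose $H_1(M)\cong\ZZ$, so that $M(\mu)$ is a homology sphere. By Lemma \ref{minus} and compactness, there is an $\ep>0$ such that every $SU(2)$ representation has $\xi(\la)\in[-\frac12+\ep,\frac12-\ep]$. Choose a smooth odd function $g\colon\TT\to\RR$ equal to $-qx/p$ on this interval. There is a holonomy perturbation along the core of $M(\mu)$ whose solutions are the representations of $M$ with
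$$\xi(\mu)=g(\xi(\la));$$
see \cite{BD,KM1}. An abelian representation has $\xi(\la)=0$, and the same holds infinitesimally. So when $g$ is scaled down to zero, the trivial connection remains the only reducible solution and remains nondegenerate. As in \cite{BD}, this perturbation therefore computes the Floer homology of $M(\mu)$.

Every solution has $\xi(\ga)=0$ and hence is reducible. Thus the Floer homology vanishes, and Theorem \ref{lpz} contradicts Lemma \ref{minus}.

\medskip
For (ii), note that $H_1(M)=\ZZ\oplus H_1(Y')$. By (i), $Y'$ has a nontrivial character $\chi$. Represent $\pi_1M(\la)=\langle t\rangle*\pi_1Y'$ in $U(2)$ by $e(\chi)\oplus1$ on the second factor, with $t$ arbitrary. The word $\mu$ has exponent sum $\pm1$ in $t$. The resulting map $t\mapsto\mu(t)$ of $U(2)$ has degree $\pm1$ \cite{GR}, so it is onto. If $|p|\ge2$, choose $t$ so that $\mu(t)$ is not diagonal and has eigenvalues $1$ and $e(1/p)$. This is an irreducible representation killing $\ga$, a contradiction.

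\medskip
For (iii), suppose that $J\cup J'$ misses $\tS$. By approximating $J$ and sliding its ends, we may take it to be a smooth, properly embedded arc from $(\frac14,0)$ to $(\frac14,1)$, vertical near its ends. By (ii), the coordinates $(z,f)=(\xi(\la),2\xi(\ga))$ identify $\hT$ with $\RR/\ZZ\times\RR/2\ZZ$. On the annulus $0<z<\frac12$ consider the involution $\iota(z,f)=(\frac12-z,-f)$. The simple closed curve $c_1=J\cup\iota(J)$ contains no boundary character of an $SU(2)$ representation of $M$. It is isotopic to $c_0=\{z=\frac14\}$ through $\iota$-invariant curves. Lemma \ref{flux} gives a Hamiltonian supported in the annulus which carries $c_0$ to $c_1$. Extend it to an even function on $\hT$.

We now use the closure of \cite{KM2}. Let $\Sigma$ be a once punctured torus, and form $N=M\cup(\Sigma\times S^1)$ by gluing the $S^1$ fiber to $\la$. This manifold is irreducible. Take curves $x,y\subset\Sigma$ meeting once, and let $w$ be dual to $x\times\{pt\}$. Then $w$ is odd on $y\times S^1$. For a projectively flat connection on $\Sigma\times S^1$, the $SU(2)$ holonomies of $y$ and of the fiber anticommute. Hence the fiber has trace zero, and the boundary characters lie on $\pm c_0$. Theorem \ref{shear} gives $I^w(N)=0$, contradicting Theorem \ref{nonzero}(i).
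\end{proof}

\section{Bifurcation arguments}\label{s4}

This section is devoted to the remaining type.

\begin{prop}\label{IIb}
If $M$ has Type IIb and $\ga$ is abelian, then $S$ crosses.
\end{prop}

We will count the branches of irreducible representations which leave certain circles of abelian ones. For knots in homology spheres, such counts were related to signatures by Herald \cite{Her}. Our argument is finite dimensional. It borrows from the global bifurcation theory of Alexander and Yorke \cite{AY} the device of adding the gradient of a conserved quantity to the equations.

\subsection{Unfolding the equations}

Define the \emph{angle} of an element of $SU(2)$ to be the number $\be\in[0,\pi]$ for which its eigenvalues are $e^{\pm i\be}$. On $\mathcal R=\Hom(\pi_1M,SU(2))$, let $\be$ denote the angle of the image of $\la$. Then $\be<\pi$ by Lemma \ref{minus}, and $z=\pm o\be/2\pi$. Put $\be_0=2\pi/o$.

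Let $Z$ be the union of the components of $\mathcal R$ which meet $\{\be=\be_0\}$. It is compact and open in $\mathcal R$. If $\be$ takes the value $0$ or $2\be_0$ on $Z$, there is a path along which $o\be/2\pi$ runs between consecutive integers. Its interior determines a connected subset of $\tS$ whose closure meets both vertical sides, so $S$ crosses. We therefore assume, for a contradiction, that
\begin{equation}\label{trapped}
0<\be<2\be_0\quad\text{on }Z.
\end{equation}
The abelian representations in $Z$ are then precisely those with $\be=\be_0$. There are some, because $\la$ has order $o$ in $H_1(M)$.

Add tubes to $F$ until the manifold $W$ obtained by cutting $M$ along $F$ is a handlebody. Its boundary consists of two copies $F_\pm$ of $F$ and $o$ annuli, each joining $F_+$ to $F_-$. The groups $\pi_1F$ and $\pi_1W$ are free of the same rank $r$, and
$$\pi_1M=\langle\,\pi_1W,\ t\mid t\,i_+(x)\,t^{-1}=i_-(x)\text{ for }x\in\pi_1F\,\rangle.$$
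Since $\pi_1\partial W$ surjects onto $\pi_1W$, the group $\pi_1(F\cup T)$ surjects onto $\pi_1M$.

For $\tau\in\Hom(\pi_1F,SU(2))\cong SU(2)^r$, let $h(\tau)$ be the sum of the angles of the $o$ boundary curves. We use $h$ only where none of these curves has central holonomy, and there it is smooth. The annuli in $\partial W$ show that
\begin{equation}\label{conserved}
h(\rho i_+)=h(\rho i_-)\quad\text{for every }\rho\in\Hom(\pi_1W,SU(2)).
\end{equation}
The unit axes of the boundary holonomies define a class $n\in H^0(\partial F;\ad\tau)$.

\begin{lem}\label{crit}
The representation $\tau$ is a critical point of $h$ if and only if $n$ extends to a parallel section over $F$.
\end{lem}
\begin{proof}
The derivative of $h$ along $u\in H^1(F;\ad\tau)$ is the pairing of $u|_{\partial F}$ with $n$. By duality, the annihilator of the image of $H^1(F;\ad\tau)$ is the image of $H^0(F;\ad\tau)$.
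\end{proof}

Let $\phi_\nu$ be the gradient flow of $h$ for a conjugation invariant metric. For $(\rho,t)$ in a small neighborhood of $Z$ in $SU(2)^{r+1}$, and for $|\nu|<\ep$, consider the equation
\begin{equation}\label{unfold}
\rho i_-=t\,\phi_\nu(\rho i_+)\,t^{-1}.
\end{equation}

\begin{lem}\label{sols}
The solutions of (\ref{unfold}) with $\nu=0$ are the points of $Z$. The solutions with a given $\nu\ne0$ are the abelian points of $Z$.
\end{lem}
\begin{proof}
The first statement is the presentation of $\pi_1M$. If $\nu\ne0$, then (\ref{conserved}) gives $h(\phi_\nu(\rho i_+))=h(\rho i_+)$. So $\rho i_+$ is critical and is fixed by the flow, whence $(\rho,t)\in Z$. The axis of $\la$ is a parallel section of the adjoint bundle over $T$. By Lemma \ref{crit} it extends over $F\cup T$, and therefore over $M$. Thus the representation is abelian. The converse also follows from Lemma \ref{crit}.
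\end{proof}

\subsection{The linearization}

We regard $\la$ as an element of $\pi_1W$. Let $B$ be the set of triples $(\rho,t,\nu)$ as above for which $\rho(\la)=\diag(e^{i\be},e^{-i\be})$ with $0<\be<\pi$. It is a fiber of an equivariant map to $S^2$, so it is an oriented manifold of dimension $3r+2$. Taking logarithms on a basis of $\pi_1F$, we write (\ref{unfold}) as $\Psi=0$, where
$$\Psi=(\Psi',\Psi'')\colon B\longrightarrow su(2)^r=\RR^r\oplus\CC^r.$$
This map is equivariant for the circle of diagonal matrices modulo $\pm I$. The circle acts with weight one on $\CC^r$, and it acts freely on $B$ away from the set $B^0$ of diagonal triples.

The set $B^0$ is open in $U(1)^{r+1}\times\RR$, and its normal bundle has complex rank $r$. We orient $B$ by the standard orientation of $U(1)^{r+1}\times\RR$ and this complex structure. This is consistent over all of $B^0$, because the map to $S^2$ has complex linear normal derivative.

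By Lemma \ref{crit}, $\phi_\nu$ fixes $\rho i_+$ at the points of $B^0$. Thus $\Psi'|_{B^0}$ is the logarithm of a homomorphism $U(1)^{r+1}\to U(1)^r$, which is a submersion because $b_1(M)=1$. Its zero set is a nonempty finite union of annuli. On each annulus $\rho$ is constant, $t=\diag(e^{is},e^{-is})$, and the coordinates are $(s,\nu)$. The annuli are translates of one another, so their induced orientations agree with $ds\wedge d\nu$ up to a common sign. Let $A(s,\nu)$ be the normal derivative of $\Psi''$ along one of them.

\begin{lem}\label{wind}
The complex linear map $A(s,\nu)$ is invertible for $\nu\ne0$. The winding numbers of $s\mapsto\det A(s,\nu)$ for $\nu>0$ and for $\nu<0$ differ by $\pm2(o-4)$, with the same sign on every annulus.
\end{lem}
\begin{proof}
Let $\chi$ be the square of the first diagonal entry of $\rho$. In this proof all cohomology has coefficients in $\CC_\chi$. Note that $\chi(\la)=e(2/o)\ne1$. A normal vector consists of a cocycle $u$ on $\pi_1W$ with $u(\la)=0$, and a variation $v\in\CC$ of $t$. Such cocycles represent each class of $H^1(W)$ exactly once. Writing $u_\pm=ui_\pm$, we have
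$$A(u,v)=u_--e^{2is}e^{\nu H}u_+-(1-\chi)v,$$
where $H$ is the Hessian of $h$ on the space of cocycles on $\pi_1F$. It is Hermitian and vanishes on coboundaries. The last term maps $\CC$ isomorphically onto the coboundaries. So $\det A$ is a nonzero constant times the determinant of
$$\bar A\colon H^1(W)\to H^1(F),\qquad \bar Au=u_--e^{2is}e^{\nu H}u_+.$$
Both spaces have dimension $r-1$.

We next identify $H$. Represent a path of representations of $F$ by flat connections which are diagonal near $\partial F$, with first and second order terms $a_1$ and $a_2$. The off-diagonal entry $\alpha$ of $a_1$ vanishes near $\partial F$. The diagonal part of the flatness equation reads $(da_2+a_1\wedge a_1)^{\rm diag}=0$. By Stokes' theorem, the second derivative of $h$ is a fixed nonzero real multiple of $i\int_F\alpha\wedge\bar\alpha$. This is the intersection form on $H^1(F,\partial F)=H^1(F)$, which is nondegenerate. For boundary holonomies $e(\vartheta_j)$ with $0<\vartheta_j<1$, its signature is $\sum_j(1-2\vartheta_j)$, up to a universal sign \cite{APS}. Hence $H$ has signature $\kappa=\pm(o-4)$.

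Split $H^1(F)$ into the positive and negative spaces of $H$, writing $x=x^++x^-$, and use the norm $\|x\|^2=\langle|H|x,x\rangle$. Differentiating (\ref{conserved}) twice gives
$$\|u_+^+\|^2+\|u_-^-\|^2=\|u_-^+\|^2+\|u_+^-\|^2.$$
The map $u\mapsto(u_+,u_-)$ is injective, since $H^1(W)$ injects into $H^1(\partial W)$ and the annuli of $\partial W$ are acyclic. It follows that $u\mapsto(u_+^+,u_-^-)$ is an isomorphism, and that $(u_-^+,u_+^-)=U(u_+^+,u_-^-)$ for a unitary map $U$.

Multiply the negative component of $\bar A$ by $-e^{-2is}e^{\nu|H|}$. This changes both winding numbers by the same amount, and turns $\bar A$ into
$$U-D_se^{\nu|H|},\qquad D_s(x^++x^-)=e^{2is}x^++e^{-2is}x^-.$$
For $\nu<0$ the second term is a strict contraction, so the map is invertible and its determinant has winding number $0$. For $\nu>0$ the inverse of the second term is a strict contraction. The map is again invertible, and the winding number is that of $\det D_s$, namely $2\kappa$.
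\end{proof}

\subsection{Counting the branches}

\begin{proof}[Proof of Proposition \ref{IIb}]
Replace $B^0$ in $B$ by its unit normal bundle, and divide by the circle, which now acts freely. The result is an oriented manifold $\widehat B$ of dimension $3r+1$, whose boundary is the projectivized normal bundle of $B^0$. Divide $\Psi''$ by the distance to $B^0$. Then $\Psi$ induces a continuous section $\widehat\Psi$ of an oriented bundle of rank $3r$ over $\widehat B$. On the boundary it is given by $\Psi'$ and the normal derivative of $\Psi''$.

By Lemmas \ref{sols} and \ref{wind}, every zero of $\widehat\Psi$ lies over the compact set $(Z\times\{0\})\cap B$. The zero set is therefore compact. A small generic perturbation makes it a compact oriented 1-manifold, so the signed number of zeros on $\partial\widehat B$ is $0$.

Since $\Psi'|_{B^0}$ is a submersion, this number is a sum over the annuli. The term for one annulus counts the zeros of $A(s,\nu)$, regarded as a section of $\Hom(\mathcal O(-1),\CC^r)$ over the product of the annulus with $\CC P^{r-1}$. Perturb $A$ near $\nu=0$ so that $\det A$ has transverse zeros. Each then has a one dimensional kernel and contributes the local degree of $\det A$. By Lemma \ref{wind}, the total is $\pm2(o-4)$ times the number of annuli. This is nonzero because $o$ is odd. Hence (\ref{trapped}) is false, and $S$ crosses.
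\end{proof}

\section{Gluing representations along a torus}\label{s5}

In this section $Y=M_1\cup_TM_2$ is a rational homology sphere and the $M_i$ are knot manifolds. Subscripts indicate the side. Since $\la_1\cdot\la_2\ne0$, the map $(\ell_1,\ell_2)\colon\hT\to\TT^2$ is onto. Put
$$\ga_1=o_2\la_2,\qquad\ga_2=o_1\la_1,\qquad S_i=S(M_i,\ga_i).$$

\subsection{Chains}

\begin{lem}\label{chain}
Let $\si_1,\dots,\si_n$ be $U(2)$ representations, alternately of $M_1$ and of $M_2$ and starting with either. Suppose their coordinates satisfy
\begin{equation}\label{rec}
z_{j-1}+f_j+z_{j+1}=0\quad(1\le j\le n),\qquad z_0=z_{n+1}=0.
\end{equation}
If some $\si_j$ is irreducible, then $Y$ has a nonabelian $U(n+1)$ representation.
\end{lem}
\begin{proof}
Let $M_{(j)}$ be the side on which $\si_j$ is defined, continuing the alternation to $j=0$ and $j=n+1$. Let $\ell_{(j)}$ be the corresponding map, and let $(a_j,b_j)$ be the boundary characters of $\si_j$. Thus
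$$\ell_{(j)}(a_j)=z_j,\qquad\ell_{(j)}(a_j-b_j)=2z_j,\qquad\ell_{(j\pm1)}(a_j-b_j)=f_j.$$
Choose $c_0\in\hT$ with $\ell_{(0)}(c_0)=0$ and $\ell_{(1)}(c_0)=z_1$, and set $c_j=c_{j-1}-(a_j-b_j)$. Induction using (\ref{rec}) gives
$$\ell_{(j)}(c_j)=-z_j,\qquad\ell_{(j+1)}(c_j)=z_{j+1}\qquad(0\le j\le n).$$
In particular $\ell_{(j)}(c_{j-1}-a_j)=0$, so $c_{j-1}-a_j$ extends over $M_{(j)}$. Twisting $\si_j$ by an extension changes its boundary characters to $(c_{j-1},c_j)$. Likewise, $c_0$ extends over $M_{(0)}$ and $c_n$ extends over $M_{(n+1)}$.

Number the coordinates of $\CC^{n+1}$ from $0$ to $n$. Let $\pi_1M_{(j)}$ act on coordinates $j-1$ and $j$ by the twist of $\si_j$. Let $\pi_1M_{(0)}$ act on coordinate $0$, and $\pi_1M_{(n+1)}$ on coordinate $n$, by the extensions of $c_0$ and $c_n$. This defines representations of both sides, each restricting to $\bigoplus_je(c_j)$ on $T$. They glue to the required representation.
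\end{proof}

Taking $n=1$, we see that if $Y$ has no nonabelian $U(2)$ representation, then $\ga_1$ and $\ga_2$ are abelian classes.

\subsection{Solving the chain equations}

The following is a standard fact from Nielsen root theory.

\begin{lem}\label{roots}
A continuous map $\Phi\colon\TT^m\to\TT^m$ of degree $d\ne0$ has at least $|d|$ distinct zeros.
\end{lem}
\begin{proof}
Let $L$ be the linear covering map which agrees with $\Phi$ on $\pi_1$. Then $\Phi=L\circ\Phi'$, where $\Phi'$ is homotopic to the identity and hence onto. The kernel of $L$ has $|d|$ points.
\end{proof}

\begin{prop}\label{glue}
If $\ga_1$ and $\ga_2$ are abelian and both $S_1$ and $S_2$ cross, then $Y$ has a nonabelian unitary representation of dimension at most $6$.
\end{prop}
\begin{proof}
Let $\Gamma=(z,f)$ and $\Gamma'=(z',f')$ be the loops in $S_1$ and $S_2$ given by Lemma \ref{loop}. Put $k=\deg f$ and $k'=\deg f'$, so that $kk'\in\{-1,0,1\}$.

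\medskip\noindent
{\sc Case 1:} $kk'=-1$. The sequence $\Gamma(s),\Gamma'(t)$ satisfies (\ref{rec}) at the zeros of
$$\Phi(s,t)=\big(f(s)+z'(t),\ z(s)+f'(t)\big).$$
The degree is $kk'-1=-2$.

\medskip\noindent
{\sc Case 2:} $kk'=0$. The sequence $\Gamma(s),\Gamma'(t),\Gamma(s)$ satisfies (\ref{rec}) at the zeros of
$$\Phi(s,t)=\big(f(s)+z'(t),\ 2z(s)+f'(t)\big).$$
The degree is $kk'-2=-2$.

\medskip\noindent
{\sc Case 3:} $kk'=1$. The sequence $\Gamma(s),\Gamma'(t),\Gamma(u),\Gamma'(t),\Gamma(s)$ satisfies (\ref{rec}) at the zeros of
$$\Phi(s,t,u)=\big(f(s)+z'(t),\ z(s)+f'(t)+z(u),\ 2z'(t)+f(u)\big).$$
The degree is
$$\det\begin{pmatrix}k&1&0\\1&k'&1\\0&2&k\end{pmatrix}=k(kk'-3)=\pm2.$$

\medskip
In each case $\Phi$ has two distinct zeros. If all the $z_j$ vanish in a solution of (\ref{rec}), then so do all the $f_j$. Since each loop passes through $(0,0)$ at most once, this happens for at most one zero of $\Phi$. At another zero some $z_j\ne0$, so $\si_j$ is irreducible. Lemma \ref{chain} gives a nonabelian representation of dimension $3$, $4$ or $6$.
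\end{proof}

\section{Applications}\label{s6}

We now prove the theorem of the introduction, treating rational homology spheres and manifolds with $b_1>0$ separately.

\subsection{Toroidal rational homology spheres}

\begin{thm}\label{qhs}
An irreducible toroidal rational homology sphere $Y$ has a nonabelian unitary representation of dimension at most $6$.
\end{thm}
\begin{proof}
An incompressible torus splits $Y$ into knot manifolds $M_1$ and $M_2$. We may assume that every $U(2)$ representation of $Y$ is abelian, so that $\ga_1$ and $\ga_2$ are abelian classes.

Suppose both sides had nontrivial characters $\chi_i$ vanishing on $T$. Then $e(\chi_1)\oplus1$ and a generic conjugate of $e(\chi_2)\oplus1$ would glue to a nonabelian representation. So we may assume that $H_1(M_2)\cong\ZZ$, and in particular $o_2=1$. By Proposition \ref{IIc}(i), $M_2$ has Type I. By Proposition \ref{I}, $S_2$ crosses.

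If $M_1$ has Type I, IIa or IIb, then $S_1$ crosses by Proposition \ref{I}, \ref{IIa} or \ref{IIb}. Proposition \ref{glue} completes the proof in these cases.

Suppose $M_1$ has Type IIc. By Proposition \ref{IIc}(ii), $\la_1\cdot\la_2=\pm1$. Take a path $(z',f')$ across $\tS_2$ whose interior lies in the open square. By Lemma \ref{corner} neither end is a corner, so $0<f'<1$ throughout. Apply Proposition \ref{IIc}(iii) to the path $J=(f'/2,z')$. Since $S_2=-S_2$, every point $(z,f)$ of $J\cup J'$ satisfies $(-f,-2z)\in S_2$. One of these points lies in $S_1$, and it has $z\ne0$. The sequence
$$(z,f),\quad(-f,-2z),\quad(z,f)$$
satisfies (\ref{rec}), and Lemma \ref{chain} gives a nonabelian $U(4)$ representation.
\end{proof}

\subsection{Manifolds with positive first Betti number}

Here Theorem \ref{nonzero} provides $SO(3)$ representations. The only difficulty is that they might all have image the Klein four-group.

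\begin{thm}\label{betti}
Let $Y$ be closed and irreducible, with $b_1(Y)>0$ and $\pi_1Y\not\cong\ZZ^3$. Then $Y$ has a nonabelian unitary representation of dimension at most $4$.
\end{thm}
\begin{proof}
Suppose not. Let $V=H^1(Y;\ZZ/2)$ and $m=\dim V$. A plane $P=\langle a,b\rangle\subset V$ determines a representation $\rho_P$ in $SO(3)$, the sum of the three nontrivial sign characters in $P$. Its second Stiefel--Whitney class is $w(P)=a^2+ab+b^2$. We make two observations.
\begin{enumerate}
\item[(a)] The class $w(P)$ is nonzero on $H_2(Y;\ZZ)$. Otherwise $\rho_P$ would lift to $U(2)$, and any lift is nonabelian.
\item[(b)] If $P'=\langle a',b'\rangle\ne P$, then $w(P')\ne w(P)$. Otherwise $(\rho_P,\rho_{P'})$ would lift to $SO(4)$. Commutators in the lift are the signs given by the nonzero form $a\wedge b+a'\wedge b'$, so the lift would be nonabelian.
\end{enumerate}
Counting planes, (b) gives $(2^m-1)(2^m-2)/6\le2^m$. Hence $m\le3$.

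Let $R$ be a connected nonseparating surface of minimal genus in its class, and choose $w$ odd on $R$. An $SO(3)$ representation with $w_2\equiv w$ is abelian, and it does not reduce to $SO(2)$. It is therefore conjugate to some $\rho_P$. Such a plane exists by Theorem \ref{nonzero}, and it is unique by (b).

For a nontrivial sign character $\chi$ we have $H^1(Y;\RR_\chi)=0$, since a nonzero class would give a nonabelian $O(2)$ representation. Thus $\rho_P$ is nondegenerate. The group $V$ acts transitively on the determinant one gauge orbits lying over $\rho_P$, with stabilizer $P$. Therefore $\dim I^w(Y)\le2^{m-2}\le2$. By Theorem \ref{nonzero}(i) and irreducibility, $R$ is an incompressible torus.

Let $c\in V$ be dual to $R$. Squares vanish on orientable surfaces, so $abc\ne0$ for every basis $a,b$ of $P$. Since $c^2=0$, it follows that $c\notin P$, and so $m=3$. Every element of $\Lambda^2V$ is now decomposable. By (a), the cup product embeds $\Lambda^2V$ in $\Hom(H_2(Y;\ZZ),\ZZ/2)$. Hence $b_1(Y)=3$, and the integral triple cup product is nonzero.

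Surfaces such as $R$ span $H_2(Y;\ZZ)$. So $Y$ contains three incompressible tori with nonzero triple intersection number. Each can be isotoped into the characteristic Seifert submanifold, and then made vertical or horizontal \cite{J}. No two can be disjoint, so they lie in the same component. Three vertical tori have triple intersection number zero, so one of them is horizontal. Then $Y$ is Seifert fibered and finitely covered by $T^3$. Since $b_1(Y)=3$, we get $\pi_1Y\cong\ZZ^3$, a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $Y$ be a closed orientable 3-manifold with nonabelian fundamental group, no prime summand of which is a hyperbolic rational homology sphere. Then $Y$ has an irreducible unitary representation of dimension between $2$ and $6$.
\end{thm}
\begin{proof}
It suffices to find a nonabelian representation of dimension at most $6$. If all the summands have abelian fundamental group, then two of them have nontrivial characters. These give a nonabelian $U(2)$ representation of the free product. Otherwise we pass to a summand, and so assume that $Y$ is irreducible.

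By Theorems \ref{qhs} and \ref{betti} and geometrization, we may further assume that $Y$ is a rational homology sphere which is Seifert fibered over $S^2(p_1,p_2,p_3)$, with all $p_i\ge2$. The angles $\theta_i=\pi\lfloor p_i/2\rfloor/p_i$ lie in $[\pi/3,\pi/2]$, so
$$|\theta_1-\theta_2|<\theta_3<\theta_1+\theta_2\le\pi.$$
Hence there are noncommuting elements of $SU(2)$ with these angles and with product $I$. They define an $SO(3)$ representation of the orbifold group, and thus of $\pi_1Y$. Since $H^2(Y;U(1))=0$, it lifts to $U(2)$, and the lift is nonabelian.
\end{proof}

\subsection{Concluding remarks}

The best constant in Theorem \ref{main} is at least $3$. Indeed, one of Motegi's manifolds \cite{M} is a union of two trefoil exteriors with first homology of order $37$. Its $SU(2)$ representations are abelian, and because $37$ is odd, every $U(2)$ representation is a twist of one of them.

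The bound $3$ holds for any union of two nontrivial knot exteriors in $S^3$ whose first homology has prime power order. An Alexander polynomial does not vanish at a root of unity of prime power order. So by Lemma \ref{corner}, the loop $\Gamma'$ constructed in Lemma \ref{loop} misses $(0,0)$ and has $k'=0$. The map in Case 1 of Proposition \ref{glue} then has degree $-1$, and any zero of it gives a nonabelian $U(3)$ representation. We do not know whether $3$ suffices in general.

Our methods say nothing about hyperbolic rational homology spheres. By Theorem \ref{main}, a uniform bound for these would give one for all closed orientable 3-manifolds with nonabelian fundamental group.

\end{document}
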